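\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ov}{\overline}
\newcommand{\B}{\mathfrak B}
\newcommand{\m}{\mathfrak m}
\newcommand{\T}{\mathcal T}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{\bf Everywhere regularity of CR mappings into general strongly pseudoconvex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for an open dense set of strongly pseudoconvex hypersurfaces $M'\subset\C^{N+1}$, every CR mapping of class $C^{N-n+1}$ from any smooth strongly pseudoconvex hypersurface $M\subset\C^{n+1}$ into $M'$ is smooth at every point. The codimension is arbitrary, and $O(N^{1/n})$ derivatives are enough. The result follows from a $C^\infty$ reflection principle for essentially finite mappings.
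\end{abstract}

\section{Introduction}

This paper is concerned with the question whether a finitely differentiable CR mapping $F$ between smooth hypersurfaces $M\subset\C^{n+1}$ and $M'\subset\C^{N+1}$, $N>n$, is smooth at \emph{every} point. For real analytic strongly pseudoconvex hypersurfaces, Forstneri\v c [Fr] and Huang [Hu] obtained analyticity on a dense open set. Berhanu and Xiao proved the smooth counterpart for mappings of class $C^{N-n+1}$, first for strongly pseudoconvex targets [BX1] and then for Levi-nondegenerate targets of suitable signature [BX2]. These results leave a closed nowhere dense set on which nothing is known about $F$. Here we show that this set is empty for a general target, in every codimension and for every strongly pseudoconvex source. The targets that we exclude are defined by algebraic conditions of arbitrarily large codimension on their jets.

The equidimensional theory goes back to [Fe], [Le], [Pi], [NWY] and [BJT]. Regularity on a dense open set has been extended to Levi-degenerate targets in [KLX], [LM2] and [GL]. For real analytic hypersurfaces, analyticity at a prescribed point was proved by Mir [Mi] for spherical targets, by Pinchuk and Sukhov [PS] for $C^\infty$ mappings when $N\le 2n$, and by Coupet, Pinchuk and Sukhov [CPS] and Damour [Da] for $C^\infty$ mappings whose characteristic variety is zero-dimensional. For smooth hypersurfaces in arbitrary codimension, the criteria that we know at a prescribed point are rank conditions on the mapping: the finite nondegeneracy of Lamel [La], and the constant rank condition of [BX1], [BX2]. Both lead to equations that can be solved by the implicit function theorem. We replace them by the condition that these equations have an isolated solution, of any multiplicity. Unlike nondegeneracy, this condition can be guaranteed for all mappings at once by the choice of the target.

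In Section 2 we state the results and give two examples. The reflection principle is proved in Section 3. We work there over Robinson's field of asymptotic numbers, in which smooth hypersurfaces become analytic and flat error terms vanish. In Section 4 we show that the reflection principle applies to all mappings into a general target.

\section{Main results and preliminaries}

Throughout, $N>n\ge1$ and smooth means $C^\infty$. A CR mapping $F:M\to M'$ is CR transversal at $p$ if $dF(\C T_pM)\not\subset T^{1,0}M'+T^{0,1}M'$. Let $k(n,N)$ be the least integer $k$ such that
\begin{equation}\label{k}
\binom{n+k}{n}\ge N+1 .
\end{equation}
Then $k(n,N)\le N-n+1$ and $k(n,N)<(n!\,(N+1))^{1/n}$. Moreover $k(n,N)=2$ when $N\le n(n+3)/2$. Our main result is the following.

\begin{theorem}\label{main}
There are an integer $l$ and a real algebraic set $\Sigma$, of codimension greater than $2N+2$ in the space of $l$-jets of real functions on $\C^{N+1}$, with the following property. Let $M\subset\C^{n+1}$ be a smooth strongly pseudoconvex hypersurface, let $M'\subset\C^{N+1}$ be a smooth hypersurface with defining function $\rho$, and let $F:M\to M'$ be a CR mapping of class $C^{k(n,N)}$. Let $p\in M$, and assume that the $l$-jet of $\rho$ at $F(p)$ is not in $\Sigma$. Then $F$ is smooth near $p$ in each of the following cases.
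\begin{itemize}
\item[(a)] $M'$ is strongly pseudoconvex at $F(p)$.
\item[(b)] $M'$ is Levi-nondegenerate at $F(p)$, $F$ is CR transversal at $p$, and the Levi form of $M'$ has exactly $n$ eigenvalues of the sign that it takes on $dF(T^{1,0}_pM)$.
\end{itemize}
By increasing $l$, the codimension of $\Sigma$ can be made arbitrarily large.
\end{theorem}

The signature hypothesis of [BX2] implies the one in (b), but (b) puts no bound on $N$. We call $M'$ \emph{general} if the $l$-jet of some defining function avoids $\Sigma$ at all points of $M'$.

\begin{Corollary}\label{cor}
The general hypersurfaces form an open dense subset of the compact smooth strongly pseudoconvex hypersurfaces of $\C^{N+1}$. If $M'$ is one of them, then every CR mapping of class $C^{k(n,N)}$, and in particular of class $C^{N-n+1}$, from a smooth strongly pseudoconvex hypersurface $M\subset\C^{n+1}$ into $M'$ is smooth on all of $M$. If $M$ and the defining function of $M'$ are real analytic, the mapping is real analytic on all of $M$.
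\end{Corollary}

We make no claim about the exceptional targets, which include the sphere. Also, in contrast to [BX1] and [BX2], our source manifold is embedded.

We now describe the condition on $F$ that underlies these results. Let $L_1,\dots,L_n$ be a basis of CR vector fields near $p$, and let $F$ be of class $C^k$. For $x\in M$ and $|\alpha|\le k$ consider the formal power series in $X=(X_1,\dots,X_{N+1})$
\[
E_\alpha(x;X)=\sum_\beta L^\alpha\big((\partial_{Z'}^\beta\rho)\circ F\big)(x)\,\frac{X^\beta}{\beta!}.
\]
They have no constant term, and the ideal they generate does not depend on the basis $L_i$.

\begin{Definition}
$F$ is \emph{$k$-finite} at $p$ if the series $E_\alpha(p;X)$, $|\alpha|\le k$, generate an ideal of finite codimension in $\C[[X]]$.
\end{Definition}

This is a finite order version of the condition in [CPS] and [Da]. Lamel's nondegeneracy is the special case in which the ideal is the maximal ideal $\m$. Since at least $N+1$ generators are needed, $k\ge2$. We denote by $\mathcal N_p$ the space of vectors in $T^{1,0}_{F(p)}M'$ that are orthogonal to $dF(T_p^{1,0}M)$ for the Levi form of $M'$.

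\begin{theorem}\label{refl}
Let $M\subset\C^{n+1}$ and $M'\subset\C^{N+1}$ be smooth hypersurfaces, and assume that the Levi form of $M$ at $p$ is not zero. Let $F:M\to M'$ be a CR mapping of class $C^k$ which is $k$-finite at $p$. If the Levi form of $M'$ is definite on $\mathcal N_p$, then $F$ is smooth near $p$.
\end{theorem}

The next two examples show that Theorems \ref{refl} and \ref{main} do not follow from Lamel's theorem.

\begin{example}
Let $M=\{\Im w=|z|^2\}$, $M'=\{\Im w=|z|^2+|u|^2+\Re(u^2\bar z^2)\}$ and $F(z,w)=(z,0,w)$. At the origin, $E_0,E_1,E_2$ are nonzero multiples of $w,z,u^2$, so $F$ is $2$-finite. It is nowhere finitely nondegenerate, because $\rho_u\circ F\equiv0$.
\end{example}

\begin{example}
Let $M'$ be any real analytic strongly pseudoconvex hypersurface, $q\in M'$ and $0\ne v\in T^{1,0}_qM'$. The equations $\rho(q,\bar y)=v\cdot\rho_{Z'}(q,\bar y)=0$ define a complex manifold of dimension $N-1\ge n$ through $q$. Choose an $n$-dimensional submanifold $Y\ni q$ of it, and an $(n+1)$-dimensional complex manifold $V\supset Y$ transversal to $M'$. Then $M=V\cap M'$ is strongly pseudoconvex and $Y$ is its Segre variety at $q$. All the vectors $L^\alpha\rho_{Z'}(q)$ annihilate $v$, so the inclusion $M\subset M'$ is not finitely nondegenerate at $q$. Thus general targets also admit mappings with degenerate points.
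\end{example}

\section{Proof of Theorem \ref{refl}}

We choose coordinates $(z,w)\in\C^n\times\C$ centered at $p$ in which $M$ is given by $\Im w=\varphi(z,\bar z,s)$, where $s=\Re w$, $\varphi(0)=0$, $d\varphi(0)=0$ and $\varphi_{z_1\bar z_1}(0)>0$. We use $x=(z,s)$ as real coordinates on $M$ and put $Z(x)=(z,s+i\varphi)$. Let $L_1,\dots,L_n$ be the CR vector fields with $L_i\bar z_j=\delta_{ij}$; they commute. By Lewy's extension theorem (see [BER]), $F$ extends holomorphically to $\Omega=\{\Im w>\varphi\}$ near $p$, and the extension is $C^k$ up to $M$.

Choose the sign of $\rho$ so that the Levi form is positive on $\mathcal N_p$. For $x\in M$ and $h\in\C^{N+1}$ put
\[
\mathcal L(h)=\sum\rho_{a\bar b}h_a\bar h_b,\qquad \ell_0(h)=\sum\rho_ah_a,\qquad
\ell_i(h)=\sum\rho_{a\bar b}h_aL_i\ov F_b\quad(1\le i\le n),
\]
with the coefficients evaluated at $x$. At $p$ the common kernel of the $\ell_i$ is $\mathcal N_p$. Hence there are $C_0,c_0>0$ such that, for $x$ in a small ball $U$ around $p$,
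\begin{equation}\label{pos}
\mathcal L(h)+C_0\sum_{i=0}^n|\ell_i(h)|^2\ge c_0|h|^2 .
\end{equation}
Let $\mu$ be the codimension of the ideal $(E_\alpha(p;\cdot))$. After shrinking $U$,
\begin{equation}\label{mu}
\dim\C[[X]]/\big((E_\alpha(x;\cdot))+\m^{\mu+1}\big)\le\mu\qquad(x\in U),
\end{equation}
because a fixed minor in the coefficients of the $E_\alpha(x;\cdot)$ is bounded away from zero on $U$.

Let $\mathcal H$ be the class of functions on $\ov\Omega$, near $p$, that are H\"older continuous with exponent $1/2$ and are finite sums $\sum c_\nu g_\nu$, with $c_\nu$ smooth and $g_\nu$ holomorphic in $\Omega$ and continuous on $\ov\Omega$. Extend the $\ov L_i$ to smooth $(1,0)$ vector fields tangent to the level sets of $\varrho=\varphi-\Im w$. The following lemma is an instance of Stein's tangential gain [St].

\begin{lemma}\label{holder}
The components of $\ov L^\alpha F$, $|\alpha|\le k$, belong to $\mathcal H$.
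\end{lemma}

\begin{proof}
They are combinations, with smooth coefficients, of functions $g$ and $\ov L_ig$, where $g\in C^1(\ov\Omega)$ is holomorphic. At distance $\delta$ from $M$, a complex disc of radius $c\sqrt\delta$ in the direction of $\ov L_i$ lies in $\Omega$. Cauchy's estimate for the bounded functions $\partial g$ gives $|\nabla\ov L_ig|\le C\delta^{-1/2}$. The Hardy--Littlewood lemma completes the proof.
\end{proof}

\subsection*{The field of asymptotic numbers}

Fix a sequence $t_j\to0$ with $0<t_j<1$, and a free ultrafilter on $\mathbb N$. ``For most $j$'' refers to this ultrafilter. Let $K$ be the ring of complex sequences with $|a_j|\le t_j^{-A}$ for some $A$ and most $j$, modulo those for which $|a_j|\le t_j^A$ for each $A$ and most $j$. With the absolute value
\[
\|a\|=\exp\big(-\lim\log|a_j|/\log t_j\big),
\]
where the limit is taken along the ultrafilter, $K$ is a complete non-archimedean field [Lu]. It is algebraically closed, since the roots of a monic polynomial are bounded in terms of its coefficients. Every positive number is of the form $\|t^a\|$. Bounded sequences belong to $K^0=\{\|a\|\le1\}$, and nonzero complex constants have absolute value $1$. The real sequences form an ordered subfield $K_\R$, in which $a>0$ and $\|b\|<\|a\|$ imply $a+b>0$. For vectors, $\|\cdot\|$ is the maximum norm.

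The power series that converge on a closed polydisc of polyradius $r$ form a Tate algebra, with the Gauss norm $\|\sum c_\beta y^\beta\|_r=\max\|c_\beta\|r^\beta$. We use the following standard facts (see [BGR]). A Tate algebra is complete and factorial, its maximal ideals are the points of the polydisc, and the implicit function theorem holds. The Gauss norm is the supremum over the polydisc. It is also the supremum over the \emph{real} points of the polydisc, because a nonzero polynomial over the residue field of $K^0$ does not vanish at all integer points.

Fix points $p_j$ in a compact subset of $U$. They define a point $o\in K_\R^{2n+1}$, and we put
\[
\B=\{x\in K_\R^{2n+1}:\|x-o\|<1\}.
\]
A H\"older continuous function $f$ on $U$ defines a continuous function on $\B$ by $f(x)=[f(x_j)]$. If $f$ is smooth, Taylor's formula shows that on $\B$ it is the sum of its Taylor series at $o$, whose coefficients are in $K^0$. Our aim is to prove the same for $F$.

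\begin{proposition}\label{key}
On $\B$, the mapping $F$ is the sum of a power series in $x-o$ with coefficients in $K^0$.
\end{proposition}

Subtracting $F(p_j)$, we assume that $F(o)=0$. Let $\hat\rho(X,Y)\in K^0[[X,Y]]$ be the Taylor series of $\rho$ at $F(o)$, where $Y$ stands for $\ov X$. From now on $\mathcal L$ and $\ell_i$ are the forms at $o$; they satisfy (\ref{pos}) in $K_\R$. For $h\neq0$, we write $\mathrm o(h^d)$ for a quantity whose absolute value is smaller than $\|h\|^d$. If $\|\xi\|,\|\eta\|<1$ and $h=\xi-\eta\ne0$, then, as in [PS],
\begin{equation}\label{four}
\hat\rho(\xi,\bar\xi)-\hat\rho(\xi,\bar\eta)-\hat\rho(\eta,\bar\xi)+\hat\rho(\eta,\bar\eta)=\mathcal L(h)+\mathrm o(h^2).
\end{equation}
Indeed, the left side is a sum of terms $c_{\beta\gamma}(\xi^\beta-\eta^\beta)(\bar\xi^\gamma-\bar\eta^\gamma)$ with $c_{\beta\gamma}\in K^0$.

We will also use \emph{coordinates adapted to a point} $x_0\in\B$. For each $j$, translate $z$ and replace $w$ by an affine function of $(z,w)$, so that $x_{0,j}$ becomes the origin and again $\varphi(0)=0$, $d\varphi(0)=0$. The fields $L_i$ do not change, and $\varphi_{z_1\bar z_1}(0)$ stays bounded below. The changes of the real coordinates, their inverses and the new functions $\varphi$ have derivatives bounded independently of $j$. So they are given by series over $K^0$, and all that follows holds in adapted coordinates as well.

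\subsection*{Two lemmas in one variable}

Let $\varepsilon=t^a$ with $a>0$, and let $D_j=\{\sigma\in\C:|\sigma|\le\varepsilon_j,\ \Im\sigma\ge0\}$. Consider a $K$-valued function $f$ defined for all $\sigma=[\sigma_j]$ with $\sigma_j\in[-\varepsilon_j,\varepsilon_j]$. We say that $f$ \emph{extends upward with bound $B\ge0$} if for every $A>0$ there are functions $f_j$, holomorphic near $D_j$, such that $|f_j|\le t_j^{-B}$ on $D_j$ for most $j$ and
\[
\|f(\sigma)-[f_j(\sigma_j)]\|\le\|t\|^{A+1}\quad\text{for all such }\sigma .
\]
By choosing the worst $\sigma_j$ for each $j$, an estimate of this kind gives an error at most $t_j^A$ that is uniform in $\sigma_j$, for most $j$.

Put $\vartheta_x(v)=-d\varrho(i\,dZ_x(v))$. If $v_s$ is the $s$-component of $v$, then $\vartheta_x(v)=v_s+O(|d\varphi(x)||v|)$. We call a real line $x+\sigma v$ with $x\in\B$ \emph{admissible} if there is $c>0$ such that $0<|v_j|\le1$ and $\vartheta_{x_j}(v_j)\ge c|v_j|^2$ for most $j$.

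\begin{lemma}\label{up}
Let $x+\sigma v$ be admissible, let $g$ be a tuple of functions in $\mathcal H$, and let $\Phi(\sigma,y)$ converge on the polydisc $\|\sigma\|\le\|\varepsilon\|$, $\|y\|\le\|\varepsilon\|^{1/2}$. Then $\Phi(\sigma,g(x+\sigma v)-g(x))$ extends upward, with a bound that depends only on the norm of $\Phi$.
\end{lemma}

\begin{proof}
We omit the index $j$. Let $\Gamma$ be the Taylor polynomial of degree $m\ge2$ of $\sigma\mapsto Z(x+\sigma v)$. For real $|\sigma|\le\varepsilon$ and $0\le\eta\le2\varepsilon$,
\[
\varrho(\Gamma(\sigma+i\eta))\le C|v|^2\varepsilon^{m+1}-\eta\big(\vartheta_x(v)-C\varepsilon|v|^2\big).
\]
Hence $\Gamma(D+i\delta)\subset\Omega$ for $\delta=C'\varepsilon^{m+1}$. Write a component of $g$ as $\sum c_\nu g_\nu$. Let $\tilde c_\nu$ be the Taylor polynomial of degree $m$ of $c_\nu(Z(x+\sigma v))$, and put
\[
\tilde g(\sigma)=\sum\tilde c_\nu(\sigma)\,g_\nu(\Gamma(\sigma+i\delta)).
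\]
This function is holomorphic near $D$. It differs from $g(\Gamma(\sigma+i\delta))$ by $O(\varepsilon)$ on $D$, and by $O(\varepsilon^{m+1})$ for real $\sigma$. By H\"older continuity, $\tilde g-g(x)=O(\varepsilon^{1/2})$ on $D$, and $\tilde g(\sigma)-g(x+\sigma v)=O(\varepsilon^{(m+1)/2})$ for real $\sigma$. Now truncate $\Phi$, choose representatives of its coefficients, substitute $\tilde g-g(x)$ for $y$, and take $m$ large.
\end{proof}

Part (a) of the next lemma is the Schwarz reflection principle. Part (b) is a quantitative form of the local Hopf lemma of Baouendi and Rothschild [BR].

\begin{lemma}\label{one}
{\rm(a)} Let $f(\sigma)$ be a component of $F(x+\sigma v)$, where $|v_j|\le1$. Suppose that $f$ and $\bar f$ extend upward with bound $B$. Then for each $r<1$ and each $m$, on the real disc $\|\sigma\|\le r\|\varepsilon\|$, the function $f$ differs from a polynomial of degree at most $m$ by at most $\|t\|^{-B}r^{m+1}$.

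{\rm(b)} Suppose that $f$ is continuous and extends upward, that $\Re f\ge0$, and that $f=0$ near $0$. Then $\Re f(\sigma)=0$ whenever $\|\sigma\|<\|\varepsilon\|$.
\end{lemma}

\begin{proof}
We rescale so that $\varepsilon_j=1$, and omit the index $j$.

(a) We have holomorphic functions $f^\pm$ on the upper and lower half discs, bounded by $t^{-B}$ and within $t^A$ of $f$ on $[-1,1]$. Convolve them in the real direction with a bump function of width $t^{A/2}$. As $F$ is Lipschitz, the new functions are within $O(t^{A/2})$ of $f$ on $[-\frac34,\frac34]$, and their difference is $O(t^{A/2})$ in $C^1$ there. Let $H$ be the Cauchy integral, over the circle $|\sigma|=\frac34$, of the function that equals $f^\pm$ on the two half circles. Then $H$ is holomorphic and $O(t^{-B})$ for $|\sigma|\le\frac12$. In the upper half disc, $f^+-H$ is the Cauchy integral of $f^+-f^-$ over the diameter. Thus $f-H=O(t^{A/2})$ on $[-\frac12,\frac12]$. Take the Taylor polynomial of $H$ of degree $m$, with $A$ large.

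(b) Otherwise there are $0<a<b$ and $d>0$ such that $f=0$ for $|\sigma|\le\eta:=t^b$, while $\Re f\ge t^d$ on an interval of length $t^d$ contained in $|\sigma|\le t^a$. Let $f^+$ be an upward extension with bound $B$ and error $t^A$. By the two-constants theorem, $|f^+|\le t^{cA-B}$ on the circle $|\sigma-i\eta|=\eta/2$, with an absolute constant $c>0$. The residue theorem on the half disc gives
\[
\Big|\int_{-1}^1\frac{f^+(\sigma)\,d\sigma}{(\sigma^2+\eta^2)^m}\Big|\le C_m\big(t^{-B}+\eta^{-2m}t^{cA-B}\big).
\]
On the other hand, the real part of the integral is at least $2^{-m}t^{2d-2am}-2\eta^{-2m}t^A$. Choosing $m$ with $2am>B+2d$, and then $A$ large, we get a contradiction.
\end{proof}

\subsection*{A ball of analyticity}

Put $\lambda(x)=\big(L^\beta\ov F(x)-L^\beta\ov F(o)\big)_{|\beta|\le k}$. By Lemma \ref{holder}, $\|\lambda(x)\|<1$ on $\B$. Apply $L^\alpha$ to $\hat\rho(X,\ov F)$ with $X$ held constant. The chain rule gives series $\Psi_\alpha\in K^0[[\lambda,X]]$, $|\alpha|\le k$, and since $L_iF=0$,
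\begin{equation}\label{Psi}
\Psi_\alpha(\lambda(x),F(x))=0\quad(x\in\B),\qquad \Psi_\alpha(0,X)=E_\alpha(o;X).
\end{equation}

\begin{lemma}\label{finite}
Let $\theta<1$ be close enough to $1$. Let $\T$ be a Tate algebra, let $\lambda$ be a tuple in $\T$ of norm at most $\theta^{\mu+1}$, and let $\T\langle X\rangle$ be the algebra of series over $\T$ that converge for $\|X\|\le\theta$. Then $\T\langle X\rangle/(\Psi_\alpha(\lambda,X))$ is a finite $\T$-module.
\end{lemma}

\begin{proof}
The minor that gives (\ref{mu}) has absolute value $1$ at $o$. So (\ref{mu}) holds over the residue field of $K^0$. If $I$ is the corresponding ideal, then $I+\m^i=I+\m^{i+1}$ for some $i\le\mu$, and $\m^\mu\subset I$ by Nakayama's lemma. Lifting this inclusion modulo $\m^{\mu+1}$, we get, for $|\gamma|=\mu$,
\[
X^\gamma=\sum_\alpha c_{\gamma\alpha}(X)\Psi_\alpha(\lambda,X)+R_\gamma(\lambda,X).
\]
Here the $c_{\gamma\alpha}$ are polynomials over $K^0$ and $R_\gamma\in K^0[[\lambda,X]]$. Each monomial of $R_\gamma$ contains a component of $\lambda$, or has degree greater than $\mu$ in $X$, or is one of finitely many whose coefficient has absolute value less than $1$. For $\theta$ near $1$ it follows that $\|R_\gamma\|\le\theta^{\mu+1}=\theta\|X^\gamma\|$. Replacing $X^\gamma$ by $R_\gamma$ repeatedly is therefore a convergent process. It shows that the monomials of degree less than $\mu$ generate the quotient.
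\end{proof}

Take for $\T$ the Tate algebra in the variables $\lambda$, with radius $\theta^{\mu+1}$. By the Cayley--Hamilton theorem, the ideal $(\Psi_\alpha)$ contains monic polynomials
\begin{equation}\label{P}
P_i(\lambda;X_i)\in\T[X_i],\qquad 1\le i\le N+1 .
\end{equation}
They depend on $\theta$, and are the analogues of the polynomial identities in [BJT].

\begin{lemma}\label{ball}
There is a ball in $\B$ on which $F$ is the sum of a convergent power series.
\end{lemma}

\begin{proof}
By (\ref{Psi}), $P_1(\lambda(x);F_1(x))=0$ on a small ball around $o$. Let $e$ be the largest integer such that $(\partial_{X_1}^eP_1)(\lambda(x);F_1(x))$ vanishes identically on some smaller ball. Then $e<\deg P_1$, and the next derivative is nonzero at some point of that ball. By the implicit function theorem, $F_1$ is an analytic function of $\lambda$ near this point. Repeating this for the other components, we obtain $F=\Phi(\lambda)$ on a ball around a point $x_0$, where $\Phi$ converges near $\lambda(x_0)$.

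Fix a basis $v_1,\dots,v_{2n+1}$ of $\R^{2n+1}$ consisting of unit vectors close to $\partial/\partial s$. The lines in these directions are admissible. The components of $F$ and of $\bar\lambda$ belong to $\mathcal H$, up to constants, and $\ov F=\ov\Phi(\bar\lambda)$. Hence, for $\|\varepsilon\|$ small, Lemmas \ref{up} and \ref{one}(a) apply with a uniform $B$ on all such lines through the ball $\|x-x_0\|\le r\|\varepsilon\|$, where $r<1$ is fixed.

Use the coordinates given by the $v_i$, centered at $x_0$. Let $I_i$ be Lagrange interpolation in the $i$-th variable at the nodes $0,\tau,\dots,m\tau$, where $\tau\in K_\R$ and $\|\tau\|=r\|\varepsilon\|$. Nonzero integers have absolute value $1$, so $I_i$ has norm $1$ on the bounded functions on the ball. Thus $\|F-I_iF\|\le\|t\|^{-B}r^{m+1}$, and the same bound holds for $F-I_1\cdots I_{2n+1}F$. So $F$ is a uniform limit of polynomials on the ball. These polynomials converge in the Gauss norm.
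\end{proof}

Suppose that $F=G$ on a ball, where $G$ is a convergent series. Taking difference quotients, we see that $F$ and $G$ have the same derivatives of order less than $k$. Those of order $k-1$ are Lipschitz, so on the ball
\begin{equation}\label{jets}
\|\partial^\gamma G\|\le1\quad(|\gamma|\le k),\qquad \ov L^\beta G=\ov L^\beta F\quad(|\beta|\le k).
\end{equation}
To obtain the last identity for $|\beta|=k$, let $f=\ov L^{\beta'}F$ with $|\beta'|=k-1$. Then $\ov L_if$ is H\"older by Lemma \ref{holder}, and $L_if$ is Lipschitz because $L_i$ acts only on the smooth coefficients. So we may take difference quotients of $f$ along the flows of $\Re L_i$ and $\Im L_i$.

We complexify by replacing $\bar z$ with an independent variable $\chi$, and put $\zeta=(\chi,\tau)$ with $\tau=s-i\varphi$. Both $(Z,\chi)$ and $(z,\zeta)$ are coordinate systems, related to $(z,\chi,s)$ by series over $K^0$. In the first $L_i=\partial/\partial\chi_i$, and in the second $\ov L_i=\partial/\partial z_i$. Since $L_iG=0$, the series $G$ depends only on $Z$ and $\ov G$ only on $\zeta$. Moreover $\hat\rho(G,\ov G)=0$.

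\subsection*{Enlarging the ball}

The next lemma is the main step. It says that $G$ continues along whole Segre varieties, with no branching. The closure of the graph over a Segre variety has been used for formal mappings in [LM1].

\begin{lemma}\label{segre}
If $F$ equals a convergent series $G$ near $x\in\B$, then $\|\ov L^\beta G(x)\|\le1$ for all multiindices $\beta$.
\end{lemma}

\begin{proof}
Fix $R<1$. Parametrize the Segre variety $S_x=\{\zeta=\zeta(x)\}$ by $u=z-z(x)$, and let $\T$ be the Tate algebra in $u$ of radius $R$. The restriction of $G$ to $S_x$ is the germ
\[
g(u)=\sum_\beta\ov L^\beta G(x)\,u^\beta/\beta!.
\]
The restriction of $L^\beta\ov G$ to $S_x$ is a combination of the constants $\partial_\zeta^\gamma\ov G(\zeta(x))$, $|\gamma|\le|\beta|$, with coefficients in $K^0[[u]]$. So it belongs to $\T$. By (\ref{jets}), the tuple
\[
\lambda_x(u)=\big(L^\beta\ov G|_{S_x}-L^\beta\ov F(o)\big)_{|\beta|\le k}
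\]
belongs to $K^0[[u]]$, and $\lambda_x(0)=\lambda(x)$. We can therefore choose $\theta$ as in Lemma \ref{finite} so that $\|\lambda_x\|_R\le\theta^{\mu+1}$ and $\|G(x)\|<\theta$, and the same $\theta$ serves for all nearby $x$. Let the $P_i$ be as in (\ref{P}).

Let $e_i\ge1$ be the least integer such that $(\partial_{X_i}^{e_i}P_i)(\lambda;G_i)$ is not identically zero near $x$. These functions are analytic, so they are all nonzero on a dense set of nearby points. By continuity it suffices to prove $\|\ov L^\beta G(x)\|\le R^{-|\beta|}$ at such a point $x$. Then, in $K[[u]][X_i]$,
\begin{equation}\label{fact}
P_i(\lambda_x(u);X_i)=(X_i-g_i(u))^{e_i}\,Q_i(u,X_i),\qquad Q_i(0,g_i(0))\ne0 .
\end{equation}

Let $\mathfrak p$ be the kernel of the homomorphism $\T\langle X\rangle\to K[[u]]$ that sends $X$ to $g(u)$, and let $\mathcal A=\T\langle X\rangle/\mathfrak p$. For \emph{every} $\alpha$, the restriction $f_\alpha(u,X)$ of $L^\alpha\hat\rho(X,\ov G)$ to $S_x$ belongs to $\T\langle X\rangle$, and it lies in $\mathfrak p$. For $|\alpha|\le k$ it equals $\Psi_\alpha(\lambda_x(u),X)$. By Lemma \ref{finite}, $\mathcal A$ is a finite extension of $\T$. It is also an integral domain.

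We claim that $\eta=G(x)$ is the only point of $\mathcal A$ over $u=0$. Let $\xi$ be such a point. Then $f_\alpha(0,\xi)=0$ for all $\alpha$. As $x$ is a real point, conjugation gives $\ov L^\alpha\hat\rho(G,\bar\xi)(x)=0$ for all $\alpha$. This means that $\hat\rho(g(u),\bar\xi)=0$, that is,
\[
\hat\rho(X,\bar\xi)\in\mathfrak p .
\]
The same is true for $\eta$, so all four terms on the left of (\ref{four}) vanish. If $h=\xi-\eta\neq0$, we get $\mathcal L(h)=\mathrm o(h^2)$. The equations $f_\alpha(0,\xi)=f_\alpha(0,\eta)$ for $|\alpha|\le1$ give $\ell_i(h)=\mathrm o(h)$ for $0\le i\le n$. This contradicts (\ref{pos}) and proves the claim.

Since $\T$ is factorial, the minimal polynomial $m_i$ of $X_i\in\mathcal A$ has coefficients in $\T$, and it divides the left side of (\ref{fact}). Every point of the subring $\T[X_i]/(m_i)$ lifts to a point of $\mathcal A$. By the claim, $g_i(0)$ is the only root of $m_i(0,\cdot)$. Hence the resultant of $m_i$ and $Q_i$ is a unit of $K[[u]]$, and $m_i=(X_i-g_i)^d$ for some $d\ge1$. The coefficient of $X_i^{d-1}$ shows that $g_i\in\T$. Finally, every $u$ with $\|u\|\le R$ lifts to a point of $\mathcal A$, at which $\|g(u)\|=\|X\|\le\theta$. So $\|g\|_R\le1$, which is the required estimate.
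\end{proof}

Let $x_0$ be the center of a ball as in Lemma \ref{ball}, and let $G$ be the series of $F$ at $x_0$. We pass to coordinates adapted to $x_0$ and put
\[
W(r)=\{(z,s)\in\B:\|z\|<r,\ \|s\|<r^2\},\qquad 0<r\le1 .
\]
Thus $W(1)=\B$. In the next two lemmas we assume that $0<r<1$, and that $G$ converges and equals $F$ on $W(r)$.

\begin{lemma}\label{conv}
$G$ converges on $W(\sqrt r)$.
\end{lemma}

\begin{proof}
In the coordinates $(z,\chi,\tau)$ we have $w=Q(z,\chi,\tau)$, where $Q$ has coefficients in $K^0$ and $Q-\tau$ vanishes to second order. The change from $(z,\chi,s)$ to $(z,\chi,\tau)$ preserves the polydiscs with radii $(r',r',r'^2)$. By Lemma \ref{segre}, each $\ov L^\beta G=\partial_z^\beta\big(G(z,Q)\big)$ has Gauss norm at most $1$ on these polydiscs, for $r'<r$. Set $\tau=0$ and $\chi=(\chi_1,0,\dots,0)$, and write $G(z,Q)=\sum H_i(z)\chi_1^i$. If $\|\cdot\|_1\in[0,\infty]$ denotes the supremum of the absolute values of the coefficients, we conclude that $\|H_i\|_1\le r^{-i}$.

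Write $Q=q_0(z)+q_1(z)\chi_1+\cdots$ and $G=\sum G_i(z)(w-q_0(z))^i$. Comparing the coefficients of $\chi_1^i$ gives
\[
H_i=q_1^iG_i+\sum_{\nu<i}c_{i\nu}G_\nu,\qquad c_{i\nu}\in K^0[[z]].
\]
We have $q_1(0)=0$, and the coefficient of $z_1$ in $q_1$ is $2\sqrt{-1}\,\varphi_{z_1\bar z_1}(0)$, which has absolute value $1$. So $(q_1,z_2,\dots,z_n)$ are coordinates of $K^0[[z]]$, and multiplication by $q_1$ preserves $\|\cdot\|_1$ on $K[[z]]$. By induction, $\|G_i\|_1\le r^{-i}$. Since $\varphi$ and $q_0$ vanish to second order, $w-q_0(z)$ has norm at most $R^2$ on the polydisc with radii $(R,R,R^2)$. Hence $G$ converges there when $R^2<r$.
\end{proof}

\begin{lemma}\label{ident}
There is $R\in(r,\sqrt r)$ such that $F=G$ on $W(R)$.
\end{lemma}

\begin{proof}
The functions $F$ and $\ov L_iF$ are Lipschitz. Hence on $W(r)$ the series $G$ and $\ov L_iG-\ov L_iF(o)$ are bounded by $\max(r,\|x_0-o\|)<1$. Gauss norms are continuous in the radius, so these series have norm less than $1$ on the polydisc with radii $(R,R,R^2)$, for some $R\in(r,\sqrt r)$. The identities $\hat\rho(G,\ov G)=0$ and $\hat\rho_Y(G,\ov G)\cdot L_i\ov G=0$ persist there. On $W(R)$ define
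\[
u_0=\hat\rho(F,\ov G),\qquad u_i=\hat\rho_Y(F,\ov G)\cdot L_i\ov G,\qquad u_i^*=\hat\rho_X(F,\ov G)\cdot\ov L_iF\quad(1\le i\le n),
\]
\[
f=-2u_0-C_0\Big(u_0^2+\sum_{i=1}^nu_iu_i^*\Big).
\]
Put $h=F-G$. Where $h=0$ we have $f=0$. Where $h\ne0$, we use the identities above, the identities $\hat\rho(F,\ov F)=\hat\rho_X(F,\ov F)\cdot\ov L_iF=0$, and (\ref{four}). They give
\[
-2\Re u_0=\mathcal L(h)+\mathrm o(h^2),\qquad u_i=\ell_i(h)+\mathrm o(h)\quad(0\le i\le n),\qquad u_i^*=-\ov{\ell_i(h)}+\mathrm o(h).
\]
Also $u_0^2=-|u_0|^2+2u_0\Re u_0=-|\ell_0(h)|^2+\mathrm o(h^2)$. Therefore, by (\ref{pos}),
\begin{equation}\label{Ref}
\Re f=\mathcal L(h)+C_0\sum_{i=0}^n|\ell_i(h)|^2+\mathrm o(h^2)>0\qquad\text{where }h\ne0 .
\end{equation}

Let $\kappa=t^b$ with $\|\kappa\|=R$. Consider the directions $v=(\kappa a,\kappa^2)$, where $a$ is $0$ or a member of the standard real basis of $\C^n$. For $x\in W(R)$ we have $|d\varphi(x_j)|\le C|x_j|\le\kappa_jt_j^c$ for some $c>0$ and most $j$. So $\vartheta_{x_j}(v_j)\ge\kappa_j^2/2$, and the line $x+\sigma v$ is admissible. It stays in $W(R)$ for $\|\sigma\|<1$. On it, $f$ is a convergent series in $\sigma$ and in the increments of $F$ and $\ov L_iF$. By Lemma \ref{up}, $f$ extends upward for every $\varepsilon$.

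If $h$ vanishes near $x$, then Lemma \ref{one}(b) and (\ref{Ref}) show that $h(x+\sigma v)=0$ for all real $\sigma$ with $\|\sigma\|<1$. Thus the interior of the zero set of $h$ is invariant under the translations by $\sigma v$. These translations generate the additive group $W(R)$, and $h$ vanishes near the origin. Hence $h=0$ on $W(R)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $r$ be the supremum of the radii $r'\le1$ such that $G$ converges and equals $F$ on $W(r')$. Lemma \ref{ball} gives $r>0$, and Lemmas \ref{conv} and \ref{ident} exclude $r<1$. So $F=G$ on $\B$. Since $\|F\|\le1$, the coefficients of $G$ belong to $K^0$. This property is preserved when we return to the original coordinates and expand at $o$.
\end{proof}

\medskip
\noindent{\bf End of the proof of Theorem \ref{refl}:} Let $U'\Subset U$ be a ball around $p$ and let $m\ge1$. We claim that the differences of order $m+1$ satisfy
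\[
|\Delta_y^{m+1}F(x)|\le C_m|y|^{m+1/2}\qquad(x\in U',\ y\text{ small}).
\]
If not, there are $p_j\in U'$ and $y_j\to0$ with $|\Delta^{m+1}_{y_j}F(p_j)|\ge|y_j|^{m+1/2}$. Form the field $K$ with $t_j=|y_j|$. Then $\|\Delta_y^{m+1}F(o)\|\ge\|t\|^{m+1/2}$. But $\Delta_y^{m+1}$ annihilates polynomials of degree at most $m$, so Proposition \ref{key} gives $\|\Delta_y^{m+1}F(o)\|\le\|t\|^{m+1}$. This contradiction proves the claim. By the characterization of H\"older spaces by differences [Tr], $F$ is of class $C^{m,1/2}$ in $U'$ for every $m$. \qed

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}

Let $k=k(n,N)$. Denote by $\mathcal Y$ the variety of polynomial mappings $Y:(\C^n,0)\to(\C^{N+1},0)$ of degree at most $k$ whose differential at $0$ is injective. For a formal series $\hat\rho(X,X')$ and $Y\in\mathcal Y$, put
\[
E_\alpha^Y(X)=\partial_\chi^\alpha\,\hat\rho(X,Y(\chi))\big|_{\chi=0},\qquad|\alpha|\le k .
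\]

\begin{lemma}\label{gen}
For every $c$ there are an integer $l$ and an algebraic set $\Sigma_\C$, of codimension at least $c$ in the space of polynomials of degree at most $l$ in $(X,X')$, with the following property. If the $l$-jet of $\hat\rho$ is not in $\Sigma_\C$, then for every $Y\in\mathcal Y$ the series $E^Y_\alpha$ generate an ideal of finite codimension, possibly the unit ideal.
\end{lemma}

\begin{proof}
The first step is a classical argument of Tougeron [To]. Let $J_d$ be the space of $d$-jets of tuples $f=(f_\alpha)_{|\alpha|\le k}$ of series in $X$. Let $V_d\subset J_d$ be the algebraic set defined by
\[
\dim\C[[X]]/((f)+\m^{d+1})>d .
\]
If the $d$-jet of $f$ is not in $V_d$, then $\m^d\subset(f)$ by Nakayama's lemma, and $(f)$ has codimension at most $d$. So $V_{d+1}$ projects into $V_d$, and the codimensions $c_d$ of the $V_d$ do not decrease.

Suppose that $c_d$ is constant for $d\ge d_0$. Then each component of $V_{d+1}$ of this codimension is the full preimage of a component of $V_d$. There are finitely many components, so for some $d_0$-jet $f$ all extensions of $f$ lie in all the $V_d$, $d\ge d_0$. By (\ref{k}), $f$ has at least $N+1$ components. Represent them by polynomials of degree at most $d_0$, and add $X_1^{d_0+1},\dots,X_{N+1}^{d_0+1}$ to $N+1$ of them. The resulting system has finitely many zeros, so it generates an ideal of finite codimension. This contradiction shows that $c_d\to\infty$.

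Let $l=d+k$ and fix $Y\in\mathcal Y$. The $d$-jet of $(E^Y_\alpha)$ is a linear function of the $l$-jet of $\hat\rho$, and this linear map is onto $J_d$. Indeed, as $Y$ is an immersion, there are polynomials $b_\alpha$ of degree at most $k$ with $b_\alpha(Y(\chi))=\chi^\alpha/\alpha!+O(|\chi|^{k+1})$, and $\sum f_\alpha(X)b_\alpha(X')$ is mapped to $(f_\alpha)$. The preimage of $V_d$ therefore has codimension $c_d$. Let $\Sigma_\C$ be the Zariski closure of the union of these preimages over $Y\in\mathcal Y$. Its codimension is at least $c_d-\dim\mathcal Y$, and it remains to take $d$ large.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}:} Apply Lemma \ref{gen} with any $c>2N+2$. Let $\Sigma$ be the set of real jets whose complexification lies in $\Sigma_\C$. Its real codimension is at least $c$.

In case (a), compose the holomorphic extension of $F$ with a local holomorphic peak function at $F(p)$. The Hopf lemma shows that $F$ is either constant near $p$ or CR transversal at $p$. So in both cases we may assume that $F$ is transversal at $p$. The Levi form of $M'$ then pulls back to a nonzero multiple of that of $M$. Hence $dF$ is injective on $T_p^{1,0}M$, and under (a) or (b) the Levi form of $M'$ is definite on $\mathcal N_p$.

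Using the commuting fields $L_i$ of Section 3, put
\[
Y(\chi)=\sum_{1\le|\alpha|\le k}L^\alpha\ov F(p)\,\chi^\alpha/\alpha! .
\]
Then $Y\in\mathcal Y$. If $\hat\rho$ is the Taylor series of $\rho$ at $F(p)$, the chain rule and the equations $L_iF=0$ give $E_\alpha(p;X)=E^Y_\alpha(X)$. By Lemma \ref{gen}, $F$ is $k$-finite at $p$, and Theorem \ref{refl} applies. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor}:} Openness holds because $\Sigma$ is closed and $M'$ is compact. For density, let $\rho$ be a defining function on a neighborhood $O$ of $M'$. For $q\in O$ and $\sigma\in\Sigma$, there is exactly one real polynomial $P$ of degree at most $l$ for which $\rho+P$ has the jet $\sigma$ at $q$, and $P$ depends smoothly on $(q,\sigma)$. Since $\Sigma$ has codimension greater than $\dim_\R O=2N+2$, these polynomials form a set of measure zero. So $\{\rho+P=0\}$ is general for almost every small $P$.

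Smoothness on all of $M$ follows from Theorem \ref{main}(a). In the real analytic case we use Damour's theorem [Da]: a $C^\infty$ CR mapping from a real analytic generic manifold that is minimal at $p$ into a real analytic set is real analytic near $p$, provided that its characteristic variety at $p$ is zero-dimensional. This variety is the common zero set of all the $E_\alpha(p;\cdot)$. Unless $F$ is constant near $p$, it is zero-dimensional, because $F$ is $k$-finite at $p$. \qed

\begin{thebibliography}{NWY}
\bibitem[BER]{BER} M. S. Baouendi, P. Ebenfelt and L. P. Rothschild, \emph{Real submanifolds in complex space and their mappings}, Princeton Univ. Press, 1999.
\bibitem[BJT]{BJT} M. S. Baouendi, H. Jacobowitz and F. Treves, On the analyticity of CR mappings, Ann. of Math. 122 (1985).
\bibitem[BR]{BR} M. S. Baouendi and L. P. Rothschild, A local Hopf lemma and unique continuation for harmonic functions, Internat. Math. Res. Notices (1993).
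\bibitem[BX1]{BX1} S. Berhanu and M. Xiao, On the $C^\infty$ version of the reflection principle for mappings between CR manifolds, Amer. J. Math. 137 (2015).
\bibitem[BX2]{BX2} S. Berhanu and M. Xiao, On the regularity of CR mappings between CR manifolds of hypersurface type, Trans. Amer. Math. Soc. 369 (2017).
\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer and R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.
\bibitem[CPS]{CPS} B. Coupet, S. Pinchuk and A. Sukhov, Analyticit\'e des applications CR, C. R. Acad. Sci. Paris 329 (1999).
\bibitem[Da]{Da} S. Damour, On the analyticity of smooth CR mappings between real-analytic CR manifolds, Michigan Math. J. 49 (2001).
\bibitem[Fe]{Fe} C. Fefferman, The Bergman kernel and biholomorphic mappings of pseudoconvex domains, Invent. Math. 26 (1974).
\bibitem[Fr]{Fr} F. Forstneri\v c, Extending proper holomorphic mappings of positive codimension, Invent. Math. 95 (1989).
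\bibitem[GL]{GL} J. Greilhuber and B. Lamel, Regularity of CR maps into uniformly pseudoconvex hypersurfaces and applications to proper holomorphic maps, arXiv:2302.14016.
\bibitem[Hu]{Hu} X. Huang, On the mapping problem for algebraic real hypersurfaces in the complex spaces of different dimensions, Ann. Inst. Fourier 44 (1994).
\bibitem[KLX]{KLX} I. Kossovskiy, B. Lamel and M. Xiao, Regularity of CR-mappings into Levi-degenerate hypersurfaces, arXiv:1609.00652.
\bibitem[La]{La} B. Lamel, A $C^\infty$-regularity theorem for nondegenerate CR mappings, Monatsh. Math. 142 (2004).
\bibitem[LM1]{LM1} B. Lamel and N. Mir, Convergence of formal CR mappings into strongly pseudoconvex Cauchy--Riemann manifolds, Invent. Math. 210 (2017).
\bibitem[LM2]{LM2} B. Lamel and N. Mir, On the $C^\infty$ regularity of CR mappings of positive codimension, Adv. Math. 335 (2018).
\bibitem[Le]{Le} H. Lewy, On the boundary behavior of holomorphic mappings, Accad. Naz. Lincei 35 (1977).
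\bibitem[Lu]{Lu} W. A. J. Luxemburg, On a class of valuation fields introduced by A. Robinson, Israel J. Math. 25 (1976).
\bibitem[Mi]{Mi} N. Mir, Analytic regularity of CR maps into spheres, Math. Res. Lett. 10 (2003).
\bibitem[NWY]{NWY} L. Nirenberg, S. Webster and P. Yang, Local boundary regularity of holomorphic mappings, Comm. Pure Appl. Math. 33 (1980).
\bibitem[Pi]{Pi} S. Pinchuk, On the analytic continuation of holomorphic mappings, Mat. Sb. 98 (1975).
\bibitem[PS]{PS} S. Pinchuk and A. Sukhov, Extension of CR maps of positive codimension, arXiv:math/0610065.
\bibitem[St]{St} E. M. Stein, Singular integrals and estimates for the Cauchy--Riemann equations, Bull. Amer. Math. Soc. 79 (1973).
\bibitem[To]{To} J.-C. Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.
\bibitem[Tr]{Tr} H. Triebel, \emph{Theory of function spaces}, Birkh\"auser, 1983.
\end{thebibliography}

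\end{document}
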